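# Soliton resolution for radial Klein–Gordon equations with a generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_{tt}-\Delta u+u=f(u)$ on $\mathbb R^N$, $N\ge3$, with a Baire-generic smooth $f$. We prove that every bounded radial solution, of any size, decomposes as $t\to\infty$ into one stationary solution and a free wave. The error tends to zero in the energy norm if $N\ge5$, and in the energy norm away from frequency zero if $N=3,4$. No damping, nondegeneracy, spectral hypothesis or Fermi golden rule is assumed.

## 1. Introduction

We study real solutions $\vec u=(u,u_t)$ in $\mathcal H=H^1\times L^2$ of
$$u_{tt}-\Delta u+u=f(u),\qquad x\in\mathbb R^N,\quad N\ge3. \tag{1}$$
The stationary solutions satisfy
$$\Delta Q-Q+f(Q)=0,\qquad Q\in H^1(\mathbb R^N). \tag{2}$$
For $f(u)=|u|^{p-1}u$, Ao, Musso and Wei [1] proved that certain sign-changing solutions of (2) are nondegenerate. Duyckaerts, Kenig and Merle [7] had introduced this notion to show that non-dispersing solutions of the critical wave equation are solitary waves. The goal behind it is the soliton resolution conjecture. For (1), the conjecture says that a bounded solution eventually consists only of a free wave and Lorentz transforms of solutions of (2).

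### Previous results

- For the focusing equation (1), the dynamics are classified below the ground state energy (Ibrahim–Masmoudi–Nakanishi [10]) and slightly above it (Nakanishi–Schlag [15]).
- With a damping term, Burq, Raugel and Schlag [3] proved radial resolution at all energies. Damping supplies a Lyapunov function, which (1) lacks.
- Komech conjectured global attraction to solitary waves for *generic* Hamiltonian equations [12]. For Klein–Gordon fields this has been proved for nonlinearities concentrated at points or of mean-field type [12, 13, 14].
- For the Schrödinger equation with $N\ge5$, Tao [17] constructed a compact attractor, without identifying its elements.
- Radial resolution is known for the massless energy-critical equation [6, 11]. See Chen–Holmer–Shen [5] for recent nonradial results on that equation.

The obstacle for (1) is the possible existence of breathers and other localized oscillations that do not radiate. Small ones have been excluded under generic conditions in several settings [2, 9, 16]. To my knowledge, no resolution theorem at arbitrary energy was known for any equation (1) that has solitons.

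### Results

Fix $\nu\in\{2,3\}$, with $\nu=3$ if $N\le4$. Fix any $f_0\in C^\infty(\mathbb R)$ with $f_0(y)=O(|y|^\nu)$ at $0$. Let $X$ be the Fréchet space of smooth functions $h$, bounded with all their derivatives, such that $h(y)=O(|y|^\nu)$ at $0$. Put $\mathcal F=f_0+X$.

We call a radial solution $\vec u\in C([0,\infty);\mathcal H)$ **bounded** if $\sup_t\|\vec u(t)\|_{\mathcal H}<\infty$ and one of the following holds:

- **(a)** $u\in L^\infty([0,\infty)\times\mathbb R^N)$.
- **(b)** $N\in\{3,5\}$, $|f_0'(y)|\le C(1+|y|^{p-1})$ with $1<p<p_*:=\frac{N+2}{N-2}$, and $u$ is the usual strong solution.

**Theorem A.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal F$ with the following property. Let $f\in\mathcal G$ and let $u$ be a bounded radial solution of (1). Then there are a radial solution $Q$ of (2), possibly zero, and a finite-energy solution $u_L$ of $u_{tt}-\Delta u+u=0$, such that*
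$$\vec u(t)=(Q,0)+\vec u_L(t)+\vec e(t),$$
*where, as $t\to\infty$,*
$$\|\vec e(t)\|_{\mathcal H}\to0\quad(N\ge5),\qquad \big\||D|\langle D\rangle^{-1}\vec e(t)\big\|_{\mathcal H}\to0\quad(N=3,4).$$

In every dimension, therefore, $\|\nabla e(t)\|_2\to0$ and $\vec e(t)\to0$ in local energy. In particular, bounded radial solutions that are periodic or almost periodic in time are stationary.

**Corollary B.** *Let $\nu=3$. Let either $N=3$ and $f_0(u)=u^3$, or $N=5$ and $f_0(u)=u^3(1+u^2)^{-2/3}$. If $f\in\mathcal G$ and $\|f-f_0\|_{C^3}$ is small, then every radial finite-energy solution either blows up in finite positive time or decomposes as in Theorem A.*

Three things are not proved here. We do not treat nonradial solutions. We do not treat a prescribed $f$, such as $u^3$ itself. For $N=3,4$ we do not exclude a remainder that spreads out at frequency zero while keeping some $L^2$ norm.

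### Idea of the proof

A limit $U$ of time translates of $u$ emits no radiation. Its regularity far from the origin therefore depends only on $f$ near $0$.

At a dense set of levels $s$, a generic $f$ has high derivatives that resemble Dirac masses. Such a spike launches a wave wherever a light ray is tangent to $\{U=s\}$. This wave must be absorbed at a second tangency, on the other side of the origin. The two critical values of $U$ then agree as functions of the ray. We show, however, that suitable high derivatives of these functions are huge and have opposite signs. This forces $U_t=0$ at the origin, and then everywhere.

The use of limit trajectories without radiation follows Komech–Komech [13]. The double Duhamel argument of §5 is adapted from Tao [17]. The new ingredient is the rigidity argument of §§3–4.

## 2. Limit solutions

In this section $f\in\mathcal F$ is arbitrary and $u$ is a bounded radial solution. Write
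$$r=|x|,\quad n=\tfrac{N-1}2,\quad c_N=n(n-1)\ge0,\quad g(y)=f(y)-y,\quad f(y)=y^\nu f_1(y),\quad \Box=\partial_t^2-\Delta .$$
The function $v=r^nu$ solves
$$v_{tt}-v_{rr}+v=H[v]:=r^{-(\nu-1)n}v^\nu f_1(r^{-n}v)-c_Nr^{-2}v, \tag{3}$$
and $(\nu-1)n\ge2$.

By Hardy's inequality, $(v,v_t)$ is bounded in $H^1(0,\infty)\times L^2(0,\infty)$. Hence $v$ is bounded in $C^{1/2}$ as a function of $(t,r)$. We also have the radial bounds $|u|\le C\min(r^{-n},r^{-(N-2)/2})$, and the orbit of $u$ is precompact in $L^q$ for $2<q<\frac{2N}{N-2}$.

Thus every sequence $t_j\to\infty$ has a subsequence along which $u(t_j+\cdot)$ converges, locally uniformly in $\{r>0\}$ and in $C_{loc}(\mathbb R;L^q)$. We call the limit $U$ a **limit solution**, and put $V=r^nU$. It obeys the same bounds and solves $\Box U=g(U)$ in distributions on $\mathbb R^{1+N}$.

**Lemma 1 (no radiation).** *Let $\hat\varphi\in C_c^\infty(\{|\tau|>1\})$, $\kappa=\sqrt{\tau^2-1}$, and*
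$$\Phi(t,\varrho)=\frac1{2\pi}\int e^{it\tau}\hat\varphi(\tau)\frac{\sin\kappa\varrho}{\kappa}\,d\tau .$$
*Then, for every $r>0$,*
$$\int V(t,r)\varphi(t)\,dt=-\int_0^\infty\!\!\int H[V](t,r+\varrho)\,\Phi(t,\varrho)\,dt\,d\varrho. \tag{4}$$

*Proof.* The inequality
$$\|\check m\|_1\le C\|m\|_2^{1/2}\|m'\|_2^{1/2} \tag{5}$$
gives $\|\Phi(\cdot,\varrho)\|_1\le C_\varphi(1+\varrho)^{1/2}$. Since $|H|\le C(r+\varrho)^{-2}$, the integrals converge absolutely.

We have $\Phi_{tt}-\Phi_{\varrho\varrho}+\Phi=0$, $\Phi(t,0)=0$ and $\Phi_\varrho(t,0)=\varphi(t)$. Put $\omega(t)=\int_0^\infty(v_t\Phi-v\Phi_t)\,d\varrho$, with $v$ evaluated at $(t,r+\varrho)$. By (3),
$$\omega'(t)=v(t,r)\varphi(t)+\int_0^\infty H[v](t,r+\varrho)\Phi(t,\varrho)\,d\varrho .$$
Restrict $\operatorname{supp}\hat\varphi$ to a fixed compact subset of $\{|\tau|>1\}$. Plancherel's theorem in $\varrho$ gives $|\omega(t)|\le C\|\varphi\|_2$. So the linear functional $\varphi\mapsto\int_0^\infty\omega'\,dt$ is bounded in $L^2$.

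This functional therefore tends to zero on the weakly null sequence $\varphi(\cdot-t_j)$. Dominated convergence gives (4). ∎

**Lemma 2 (exterior regularity).** *Let $0<R<R'$, and suppose $|U|\le\delta$ for $r\ge R$. For each $k\ge1$, the norm $\|U\|_{C^{k+1}(\mathbb R\times[R,R'])}$ is bounded in terms of $k,N,R,R',\delta$, the energy bound, and $\|f\|_{C^{k+5}[-\delta,\delta]}$.*

*Proof.* Let $\varphi$ be a Littlewood–Paley kernel at frequency $\lambda\ge4$. Write $e^{\pm i\kappa\varrho}=e^{\pm i|\tau|\varrho}e^{\pm i(\kappa-|\tau|)\varrho}$. On each half-line in $\tau$ the first factor is a translation, and $|(\kappa-|\tau|)'|\le C\lambda^{-2}$. So (5) gives
$$\|\Phi(\cdot,\varrho)\|_1\le C\lambda^{-1}(1+\varrho)^{1/2}.$$

Let $M_j=\sup_{r\ge R}\|V(\cdot,r)\|_{C^{j+1/2}(\mathbb R)}$, so that $M_0<\infty$. If $M_j<\infty$, the formula for $H$ gives $\|H[V](\cdot,r)\|_{C^{j+1/2}}\le Cr^{-2}$, with $C$ depending on $M_j$ and $\|f\|_{C^{j+4}[-\delta,\delta]}$.

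Only frequencies $|\tau|\sim\lambda$ of $H$ contribute to (4). Hence, for $r\ge R$,
$$\|\varphi*V(\cdot,r)\|_\infty\le C\lambda^{-j-3/2}\int_0^\infty\frac{(1+\varrho)^{1/2}}{(R+\varrho)^2}\,d\varrho .$$
This bounds $M_{j+1}$, and by induction $M_{k+2}$.

Equation (3) then bounds $\partial_r^2\partial_t^jV$ for $j\le k$, and interpolation bounds $\partial_r\partial_t^jV$. The remaining derivatives follow by differentiating (3). ∎

**Lemma 3.** *Limit solutions are bounded in $L^\infty$, uniformly in the choice of $(t_j)$.*

*Proof.* Only case (b) needs proof. Let $Y=rU$ if $N=3$, and $Y=r^{-1}(r^3U)_r$ if $N=5$. Then $Y_{tt}-Y_{rr}=S$, where respectively
$$S=rg(U),\qquad S=3rg(U)+g'(U)(Y-3rU).$$
Since $p<p_*$, there is an irrational $\theta\in(0,\frac12)$ with $|S|\le Cr^{\theta-2}(|Y|+r|U|)$ for $r\le1$.

Put $y(r)=\sup_t|Y(t,r)|$. By Lemma 2 and d'Alembert's formula with data on $r=1$,
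$$y(r)\le C+\int_r^1\varrho\,\sup_t|S(t,\varrho)|\,d\varrho,\qquad |Y_r(t,r)|\le C+\int_r^1\sup_t|S(t,\varrho)|\,d\varrho .$$
As $r|U|\le Cr^{-1/2}$, Gronwall's lemma gives $y\le Cr^{-1/2}$.

Suppose $y\le Cr^\alpha$ with $\alpha\in-\frac12+\theta\mathbb N_0$ and $\alpha<1$. Then $r|U|\le Cr^\alpha$; for $N=5$ use $r^3U=\int_0^r\varrho Y\,d\varrho$. Hence $|Y_r|\le C(1+r^{\alpha+\theta-1})$.

If $\alpha+\theta>0$, then $Y$ is bounded and has a uniform limit at $r=0$. This limit is zero. For $N=3$ that is clear. For $N=5$ we have $|U|\le C/r$, so any time mollification $\tilde U$ satisfies $\Delta\tilde U=O(r^{\theta-3})$. Thus $\tilde U_r=O(r^{\theta-2})$ and $\tilde Y=O(r^\theta)$.

For either sign of $\alpha+\theta$ we obtain $y\le Cr^{\min(\alpha+\theta,1)}$. After finitely many steps $y\le Cr$, so $U$ is bounded. ∎

The next estimate carries information through the origin.

**Lemma 4.** *Let $\zeta\in C_c^\infty(\mathbb R;[0,1])$ and $\zeta_\pm=\zeta(t\pm r)$. Let $w\in C^2([t_1,t_2];H^2_{loc})$ be radial, $y=r^nw$, and*
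$$\mathcal E(t)=\int_0^\infty\Big[\zeta_-(y_t-y_r)^2+\zeta_+(y_t+y_r)^2+c_N(\zeta_++\zeta_-)\frac{y^2}{r^2}\Big]dr .$$
*If the cylinder $\Omega=[t_1,t_2]\times\{r\le r_1\}$ contains the supports of $\zeta_\pm$ for these times, then*
$$\mathcal E(t_2)\le C\big(\mathcal E(t_1)+\|w\|_{L^2(\Omega)}^2+\|\Box w\|_{L^2(\Omega)}^2\big),\qquad C=C(N,t_2-t_1,\|\zeta\|_{C^3}).$$

*Proof.* By density, assume $w$ smooth. We have $(\partial_t\pm\partial_r)(y_t\mp y_r)=r^n\Box w-c_Nr^{-2}y$. Integrate by parts; the boundary terms at $r=0$ vanish. This gives
$$\mathcal E'=2\int r^n\Box w\,\big[\zeta_-(y_t-y_r)+\zeta_+(y_t+y_r)\big]dr+2c_N\int y^2\Big[\frac{\zeta_+'+\zeta_-'}{r^2}-\frac{\zeta_+-\zeta_-}{r^3}\Big]dr .$$
By Taylor's formula the last bracket is $O(\|\zeta'''\|_\infty)$. Apply Gronwall's lemma. ∎

**Lemma 5.** *$U\in C^\infty(\mathbb R^{1+N})$. Moreover, for $j\ge1$ the numbers $A_j=\sum_{i\le j}\sup_t\|\partial_t^iU(t)\|_{L^2(r\le7)}$ satisfy*
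$$A_{j+1}\le C\big(A_j+\|U\|_{C^{j+1}(\mathbb R\times[1,7])}\big), \tag{6}$$
*where $C$ depends only on $j$, $N$, $\|U\|_\infty$ and the $C^j$ norm of $f$ on $[-\|U\|_\infty,\|U\|_\infty]$.*

*Proof.* For fixed $x$ and a bounded time interval $I$, the Gagliardo–Nirenberg inequality gives
$$\|\partial_t^{l_1}U\cdots\partial_t^{l_i}U\|_{L^2(I)}\le C_{j,|I|}(1+\|U\|_\infty)^j\|U\|_{H^j(I)},\qquad l_1+\dots+l_i=j. \tag{7}$$
Thus $A_j$ controls $\Box\partial_t^jU=\partial_t^jg(U)$ in $L^2(I\times\{r\le7\})$.

Apply Lemma 4 on $[t_0-4,t_0]$ to time mollifications of $\partial_t^jU$. Take $\zeta$ supported in $(t_0-3,t_0+3)$ and equal to $1$ on $[t_0-2,t_0+2]$. The initial energy involves only $1\le r\le7$. The final energy controls $\partial_t^{j+1}U(t_0)$ in $L^2(r\le2)$. This proves (6), so every $A_j$ is finite.

Finally, suppose $U\in H^j_{loc}(\mathbb R^{1+N})$, and let $\chi$ be a cutoff. Since $U$ is bounded, $\Box(\chi U)\in H^{j-1}$. Also $\partial_t^{j+1}(\chi U)\in L^2$. The symbols $\tau^2-|\xi|^2$ and $\tau$ have no common zero except the origin, so $\chi U\in H^{j+1}$. Induction gives smoothness. ∎

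## 3. The generic nonlinearities

Fix $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$, $\int\rho=1$ and $\rho>0$ on $[-\frac12,\frac12]$. Put $\rho_\eta=\eta^{-1}\rho(\cdot/\eta)$. Let $\Gamma$ be a function with $\Gamma(B)\ge B$, to be specified in §4.

We say that $f$ has a **spike** $(k,B,\eta)$ at $s\ne0$ if $k$ is even, $B\ge k\ge6$, $0<\eta<e^{-\Gamma(B)}$, and
$$\|f\|_{C^{k-1}[-k,k]}+\|f\|_{C^{k+5}[-|s|/2,\,|s|/2]}+\big\|f^{(k)}-B^{-1}\rho_\eta(\cdot-s)\big\|_{C^0[-k,k]}<B. \tag{8}$$
Let $\mathcal G_1$ be the set of $f\in\mathcal F$ that have, at every nonzero rational $s$, spikes with arbitrarily large $k$.

**Lemma 6.** *For any choice of $\Gamma$, the set $\mathcal G_1$ is a dense $G_\delta$.*

*Proof.* For fixed $s$ and $k_0$, having a spike at $s$ with $k\ge k_0$ is an open condition. We show that it is dense.

Take $\chi\in C_c^\infty(\{|y-s|<|s|/2\})$ equal to $1$ near $s$, and put
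$$h_\eta=\chi\cdot\Big(\rho_\eta*\frac{(\cdot-s)_+^{k-1}}{(k-1)!}\Big)\in X.$$
For small $\eta$ we have $\|h_\eta\|_{C^{k-1}}+\|h_\eta^{(k)}-\rho_\eta(\cdot-s)\|_\infty\le C_{k,s}$, uniformly in $\eta$.

Given $f$, choose $k$ large and even, then $B$ large, then $\eta$ small. The function $f+B^{-1}h_\eta$ satisfies (8) and is as close to $f$ as we wish. Baire's theorem completes the proof. ∎

**Lemma 7.** *There is a dense $G_\delta$ set $\mathcal G_2\subset\mathcal F$ such that, for $f\in\mathcal G_2$, no bounded radial solution of (2) has $Q(0)\in\mathbb Q\setminus\{0\}$.*

*Proof.* Fix $\alpha\neq0$ and $E$. Consider the set of $f$ for which (2) has a radial solution with $Q(0)=\alpha$ and $\|Q\|_{H^1}+\|Q\|_\infty\le E$. It is closed, and it suffices to show that its interior is empty. Suppose $f$ is an interior point, with solution $Q$.

We have $g(\alpha)\ne0$, since otherwise $Q\equiv\alpha$. The quantity $\frac12Q'^2+\int_0^Qg$ is therefore strictly decreasing near $r=0$, and it is nonincreasing everywhere. Hence $Q(r)\ne\alpha$ for $r>0$.

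Let $L=\partial_r^2+\frac{N-1}r\partial_r+g'(Q)$, and let $\psi\not\equiv0$ be an exponentially decaying solution of $L\psi=0$ on $(0,\infty)$. Near $0$, $\psi$ has constant sign and $|\psi|+r|\psi'|\le Cr^{2-N}$. So if $h\ge0$ is a bump function with $h(\alpha)>0$ and sufficiently small support, then
$$\int_0^\infty h(Q)\psi\,r^{N-1}dr\ne0 .$$

For small $\epsilon$, let $Q_\epsilon$ be the solution for $f+\epsilon h$ with $Q_\epsilon(0)=\alpha$. It obeys the bound $E$. The derivative $z=\partial_\epsilon Q_\epsilon|_{\epsilon=0}$ satisfies $Lz=-h(Q)$ and $z(0)=z'(0)=0$.

By the radial bound, there is $R$ independent of $\epsilon$ such that $z_\epsilon=(Q_\epsilon-Q)/\epsilon$ solves $\Delta z_\epsilon=c_\epsilon(r)z_\epsilon$ with $c_\epsilon\ge\frac12$ for $r\ge R$. The maximum principle gives $|z_\epsilon(r)|\le|z_\epsilon(R)|$ there. So $z$ is bounded, and hence so is $z'$.

Green's formula now gives $\int_0^\infty\psi\,Lz\;r^{N-1}dr=0$, a contradiction. ∎

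We set $\mathcal G=\mathcal G_1\cap\mathcal G_2$.

## 4. Rigidity

**Theorem C.** *For a suitable universal $\Gamma$ and every $f\in\mathcal G_1$, every limit solution is stationary.*

### 4.1 Constants and the choice of $\Gamma$

In the estimates below, $f$, $U$ and a rational $s\ne0$ are fixed. The triple $(k,B,\eta)$ runs through a sequence of spikes at $s$ with $k\to\infty$. The function $U$ does not change along this sequence.

We write $O_*(1)$ for a quantity that, for large $k$, is bounded in terms of $k$, $B$ and an upper bound $A$ for finitely many numbers that stay fixed along the sequence. These numbers are $N$, the bounds on $u$ and $U$, $|s|^{\pm1}$, sizes of fixed sets, $C^4$ norms of $U$ and of cutoffs on those sets, and reciprocals of fixed positive lower bounds. Such a bound is **uniform in $\eta$**.

All these bounds are derived from (8) and $\eta<e^{-B}$ alone. For large $k$ we have $k,A\le B$. Take the supremum of each bound over $k,A\le B$, and then the maximum over the finitely many estimates in this section. This gives a function $\Gamma_0(B)\ge1$ that is independent of $f,U,s,\eta$ and $\Gamma$. Define
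$$\Gamma(B)=B^{4B}\,\Gamma_0(B).$$
With this choice, an estimate in this section of the form
$$c_0^k\,B^{-2}\log(1/\eta)=O_*(1),\qquad c_0>0\text{ fixed}, \tag{9}$$
is a contradiction for large $k$.

### 4.2 Transport along light rays

Extend $U$ evenly in $r$, and use the coordinates $a=t-r$, $b=t+r$. Then $U$ is smooth on $\mathbb R^2$ and $U(a,b)=U(b,a)$. From now on $r=|b-a|/2$.

The **axis** is $\{a=b\}$. A **ray** is a line $a=\text{const}$. It comes in from infinity for $b<a$ and goes out for $b>a$. Off the axis,
$$4V_{ab}=r^ng(U)-c_Nr^{-2}V,\qquad U_{ab}=\frac{n(U_b-U_a)}{b-a}+\frac{g(U)}4 . \tag{10}$$
A **null point** is a point where $U_b=0\ne U_a$. Since $U_a=U_b$ on the axis, null points lie off it. The **level** of a point is the value of $U$ there.

For $a\neq b$, let $\ell(a,b)$ be the closed half-ray that starts at $(a,b)$ and points away from the axis. Define
$$J(a,b)=\frac1{4B}\int_{\ell(a,b)}r^n\rho_\eta(U-s)\,U_a^k\,|db'| .$$
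Because $k$ is even, $J\ge0$.

**Lemma 8.** *On every fixed strip $0<r_0\le r\le r_1$,*
$$\|U\|_{C^k}+\|U_{ab}\|_{C^{k-1}}=O_*(1), \tag{11}$$
$$r^n\partial_a^{k+1}U=-\operatorname{sgn}(b-a)\,J+O_*(1). \tag{12}$$
*Moreover, $J=O_*(1)$ on any fixed compact set off the axis whose half-rays $\ell$ contain no point with $U=s$ and $U_b=0$.*

*Proof.* Choose $R>r_1+1$ so that $|U|\le|s|/2$ for $r\ge R-1$. By Lemma 2 and (8), all derivatives of $V$ of order at most $k+1$ are $O_*(1)$ on $r=R$.

Let $S$ be the right side of the first equation in (10). Suppose $\|V\|_{C^j}=O_*(1)$ on $r_0\le r\le R$, with $j\le k-1$. Then $\|S\|_{C^j}=O_*(1)$, which controls the mixed derivatives of $V$ up to order $j+2$. Integrating $4\partial_b\partial_a^{j+1}V=\partial_a^jS$ from $r=R$ controls $\partial_a^{j+1}V$, and symmetry controls $\partial_b^{j+1}V$. Induction gives (11).

By (8) and (11),
$$\partial_a^kS=B^{-1}r^n\rho_\eta(U-s)U_a^k+O_*(1).$$
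One more integration from $r=R$ gives (12).

For the last assertion, compactness gives $d>0$ such that $|U_b|\ge d$ wherever $|U-s|\le d$ on the half-rays. Let $\Theta$ be the primitive of $\rho_\eta$ with $0\le\Theta\le1$. For $\eta<d$, on the part of a half-ray where $r\le R$,
$$\int\rho_\eta(U-s)\,db\le d^{-2}\int U_b\,\partial_b\big[\Theta(U-s)\big]db\le d^{-2}\Big(2\sup|U_b|+\int|U_{bb}|\,db\Big).\qquad∎$$

**Lemma 9 (pairing).** *Let $z=(a_0,b_0)$ be a null point of level $s\in\mathbb Q\setminus\{0\}$. Suppose $dU\ne0$ at every point of level $s$ on the ray through $z$. Then this ray contains a null point of level $s$ on the other side of the axis.*

*Proof.* All the properties of $U$ established above are invariant under time reversal, so assume $b_0>a_0$. Suppose the conclusion fails. Choose a small fixed $d>0$ such that:

- $b_0>a_0+6d$;
- there is no point with $U=s$ and $U_b=0$ in $\{|a-a_0|\le d,\ b\le a\}$;
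- on $\Omega=\{|t-a_0|\le2d,\ r\le3d\}$, either $U\ne s$ everywhere, or $\Lambda:=U_t^2-|\nabla U|^2\ne0$ everywhere.

The last condition can be met because $\nabla U=0$ at $x=0$. Indeed, if $U=s$ at $(t,x)=(a_0,0)$, then $U_t\neq0$ there by hypothesis.

If $U\ne s$ on $\Omega$, put $w_0=0$. Otherwise put
$$w_0=B^{-1}\,\Xi(U-s)\,U_t^k/\Lambda,\qquad \Xi=\rho_\eta*(\cdot)_+ ,$$
so that $\Xi''=\rho_\eta$ and $0\le\Xi'\le1$. In both cases, on $\Omega$,
$$\|w_0\|_{C^1}=O_*(1),\qquad\Box w_0=B^{-1}\rho_\eta(U-s)U_t^k+O_*(1).$$
By (6) and (11), $A_k=O_*(1)$. The chain rule, (7) and (8) then show that $w=\partial_t^kU-w_0$ satisfies
$$\|w\|_{L^2(\Omega)}+\|\Box w\|_{L^2(\Omega)}=O_*(1).$$
Since $\partial_t=\partial_a+\partial_b$, estimates (11) and (12) give
$$\partial_a(r^nw)=-\operatorname{sgn}(b-a)J+O_*(1)\quad\text{on }\Omega\cap\{r\ge d\}.$$

Apply Lemma 4 on $[a_0-2d,a_0+2d]$, with $\zeta$ supported in $(a_0-d,a_0+d)$ and equal to $1$ near $a_0$. The initial energy involves only $w$ and $\partial_a(r^nw)$ at points with $|a-a_0|\le d$, $b<a$ and $r\ge d$. There $J=O_*(1)$ by Lemma 8. Hence the final energy is $O_*(1)$, and so
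$$\int\zeta(a)\,J\big(a,\,2a_0+4d-a\big)^2\,da=O_*(1). \tag{13}$$

We now bound this integral from below. For a small fixed $d'$ and $|a-a_0|\le d'$, the half-ray in (13) contains the segment $|b-b_0|\le d'$, on which $|U_a|$ is bounded below. Therefore
$$J\ge c_0^kB^{-1}P(a),\qquad P(a)=\int_{|b-b_0|<d'}\rho_\eta(U(a,b)-s)\,db .$$
We have $|U(a_0,b)-s|\le C|b-b_0|^2$ and $U_a(z)\ne0$. So there are fixed $c_1,C_1,\delta_1>0$ with the following property. If $C_1\eta\le\delta\le\delta_1$ and $|b-b_0|\le c_1\sqrt\delta$, then the image of $[a_0-\delta,a_0+\delta]$ under $U(\cdot,b)$ contains $[s-\eta,s+\eta]$.

Integrating first in $a$ gives $\int_{|a-a_0|<\delta}P\ge c\sqrt\delta$ for these $\delta$. By Hardy's inequality,
$$\int_{|a-a_0|<\delta_1}P^2\,da\ \ge\ \frac18\int_{C_1\eta}^{\delta_1}\Big(\frac1\delta\int_{|a-a_0|<\delta}P\,da\Big)^2d\delta\ \ge\ c\log\frac1\eta .$$
Together with (13), this is the contradiction (9). ∎

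### 4.3 Arcs of null points

An **arc** is a smooth graph $b=\beta(a)$ over a nontrivial compact interval, made of null points, along which either $U_{bb}\ne0$ everywhere or $U_{ab}=0\ne U_{abb}$ everywhere. Its **level function** $\sigma(a)=U(a,\beta(a))$ satisfies
$$\sigma'(a)=U_a(a,\beta(a))\ne0. \tag{14}$$
Differentiate $U_b=0$, respectively $U_{ab}=0$, implicitly along the arc, and use (11) and (14). This gives, on any fixed arc,
$$\|\beta\|_{C^{k-1}}+\|\sigma\|_{C^k}=O_*(1). \tag{15}$$

**Lemma 10.** *If $Z$ is a compact set of null points and $U(Z)$ has nonempty interior, then $Z$ contains an arc.*

*Proof.* There are three kinds of null points.

1. If $U_{bb}\ne0$, then $\{U_b=0\}$ is locally a graph over $a$.
2. If $U_{bb}=U_{ab}=0$, differentiating (10) gives $U_{abb}=nU_a/(b-a)^2\ne0$. So $\{U_{ab}=0\}$ is locally a graph over $a$.
3. If $U_{bb}=0\ne U_{ab}$, the point is critical for the restriction of $U$ to the smooth curve $\{U_b=0,\ U_{ab}\ne0\}$. By Sard's theorem the levels of such points form a $\sigma$-compact null set, which is meagre.

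Cover the points of the first two kinds by countably many compact graphs as above. Take them so short that $U$ is strictly monotone on each, and $U_{bb}$, respectively $U_{abb}$, does not vanish.

By Baire's theorem, $U(Z\cap\gamma)$ contains an interval for one of these graphs $\gamma$. The corresponding piece of $\gamma$ lies in $Z$ and is an arc. ∎

### 4.4 Proof of Theorem C

We first show that $U_t$ vanishes on the axis. Suppose instead that $U_t\ne0$ at $t=t_0$, $r=0$.

Choose a nontrivial compact interval $\Sigma\not\ni0$ of levels that are attained on the axis at points with $|t-t_0|\le1$ and $U_t\ne0$. Choose $R$ so that $U\notin\Sigma$ for $r\ge R$, and put $K=\{|t-t_0|\le10R+1,\ r\le R\}$. By Sard's theorem we may shrink $\Sigma$ so that $dU\ne0$ on $K\cap U^{-1}(\Sigma)$.

On $K\cap U^{-1}(\Sigma)$, being a null point is then the closed condition $U_b=0$. All points used below lie in this set. Those in Step 1 have $|t-t_0|\le R+1$, and the others are reached from them by at most two moves along light rays inside $\{r\le R\}$.

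**Step 1: a first arc.** Let $s\in\Sigma$, and follow the level curve $\{U=s\}$ from the axis. As long as $U_aU_b>0$, that is $|U_t|>|U_r|$, it continues as a graph $t=T(r)$ with $|T'|<1$. It cannot reach $r=R$, so it meets a point $(a,b)$ with $U_aU_b=0$. Either $(a,b)$ or $(b,a)$ is a null point of level $s$.

Lemma 10 now gives an arc $\gamma_1$ over an interval $I$, with level function $\sigma:I\to\Sigma$.

**Step 2: a second arc with the same level function.** Let $Z$ be the set of null points $(a,b)$ with $a\in I$ and $U(a,b)=\sigma(a)$ that lie on the side of the axis opposite to $\gamma_1$. This set is compact.

By Lemma 9, the projection of $Z$ contains every $a\in I$ with $\sigma(a)\in\mathbb Q$, and hence all of $I$. By Lemma 10, $Z$ contains an arc $\gamma_2$. After shrinking $I$, the arcs $\gamma_1,\gamma_2$ lie over $I$, on opposite sides of the axis, and have the same level function $\sigma$.

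**Step 3: the top derivative of the level function.** Let $b=\beta(a)$ be either arc. We claim that $I$ can be shrunk so that the following holds. For every $a\in I$ with $s=\sigma(a)\in\mathbb Q$, along the spikes at $s$,
$$\sigma^{(k+1)}(a)=(\partial_a^{k+1}U)(a,\beta(a))+O_*(1). \tag{16}$$

Differentiate (14) $k$ times. By (11), the mixed derivatives of $U$ of order $k+1$ are $O_*(1)$. With (15), this gives
$$\sigma^{(k+1)}=\partial_a^{k+1}U+U_{ab}\,\beta^{(k)}+O_*(1).$$
If $U_{ab}\equiv0$ on the arc, we are done. Otherwise shrink $I$ so that $U_{ab}\ne0$ on the arc. Then $U_{bb}\neq0$ and $\beta'=-U_{ab}/U_{bb}\ne0$. It remains to prove that $\beta^{(k)}(a)=O_*(1)$.

Let $I'$ be the closed set of $a\in I$ for which the ray through the mirror point $(\beta(a),a)$ contains a null point of level $\sigma(a)$.

*Case $I'\ne I$.* Shrink $I$ so that it avoids $I'$. By symmetry and Lemma 8,
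$$(\partial_b^{k+1}U)(a,\beta(a))=(\partial_a^{k+1}U)(\beta(a),a)=O_*(1).$$
Differentiating $U_b(a,\beta(a))=0$ exactly $k$ times gives
$$(\beta')^k\partial_b^{k+1}U+U_{bb}\,\beta^{(k)}=O_*(1).$$
Hence $\beta^{(k)}(a)=O_*(1)$.

*Case $I'=I$.* Apply Lemma 10 to the compact set of null points $(\beta(a),b')$ of level $\sigma(a)$, with $a\in I$. We obtain a third arc whose level function satisfies $\tilde\sigma\circ\beta=\sigma$ on a subinterval. Replace $I$ by this subinterval. By (15), both $\sigma$ and $\tilde\sigma$ are $O_*(1)$ in $C^k$, and $\tilde\sigma'\ne0$. So $\beta=\tilde\sigma^{-1}\circ\sigma$ is $O_*(1)$ in $C^k$.

This proves (16). All choices of arcs and intervals were made independently of $s$.

**Step 4: the contradiction.** Apply Step 3 to both arcs in turn. Then fix $a\in I$ with $s=\sigma(a)$ rational. Let $z_1,z_2$ be the corresponding points of the two arcs, at radii $r_1,r_2$. By (16),
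$$\partial_a^{k+1}U(z_1)-\partial_a^{k+1}U(z_2)=O_*(1).$$
The two points are on opposite sides of the axis, so (12) turns this into
$$r_1^{-n}J(z_1)+r_2^{-n}J(z_2)=O_*(1).$$
Both terms are nonnegative.

Since $z_1=(a,b_1)$ is a null point, $|U(a,b)-s|\le C|b-b_1|^2$. So $\rho_\eta(U-s)\ge c/\eta$ on an initial segment of $\ell(z_1)$ of length $c\sqrt\eta$. Hence
$$J(z_1)\ge c_0^kB^{-1}\eta^{-1/2}\ge c_0^kB^{-2}\log(1/\eta).$$
This is the contradiction (9). Therefore $U_t=0$ on the whole axis.

**Step 5: propagation from the axis.** Return to the variables $(t,r)$. The smooth radial function $w=U_t$ satisfies
$$w_{rr}+\tfrac{N-1}rw_r-w_{tt}+g'(U)w=0,\qquad w=w_t=w_r=0\ \text{ at }r=0 .$$
For $0\le r<T$, put $E(r)=\int_{|t|<T-r}(w_t^2+w_r^2+w^2)\,dt$. In $E'$, the boundary terms and the term $-\frac{2(N-1)}r\int w_r^2\,dt$ are nonpositive. Hence $E'\le CE$ and $E(0)=0$. As $T$ is arbitrary, $w\equiv0$. ∎

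## 5. Proof of Theorem A

Let $f\in\mathcal G$, and let $u$ be a bounded radial solution.

### The stationary part

Fix $2<q<\frac{2N}{N-2}$. The $\omega$-limit set of $u(t)$ in $L^q$ is nonempty, compact and connected. By Theorem C and Lemma 3, it consists of uniformly bounded radial solutions of (2).

On this set the map $Q\mapsto Q(0)$ is continuous by elliptic regularity, and injective by ODE uniqueness. Its image is an interval, which by Lemma 7 contains no nonzero rational. So the image is a point, and $u(t)\to Q$ in $L^q$ for a single $Q$.

### The source term

Put $F=f(u)-f(Q)$ and $\mu(t)=\|F(t)\|_2$. We claim that
$$\int_t^{t+1}\mu\longrightarrow0. \tag{17}$$
For $r\ge1$ we have $|F|\le Cr^{-2}|u-Q|$, which tends to zero in $L^2$. For $r\le1$ in case (a), we have $|F|\le C|u-Q|$.

In case (b), the subcritical local theory [8] bounds $u$ in $L^{p_*}([t,t+1];L^{2p_*})$ in terms of $\sup_t\|\vec u\|_{\mathcal H}$. By interpolation, $u-Q\to0$ in $L^p([t,t+1];L^{2p}(r\le1))$. Hölder's inequality gives (17).

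Split $F=F^{in}+F^{out}$ smoothly, with supports in $\{r\le2\}$ and $\{r\ge1\}$. The radial bounds give
$$\|\langle x\rangle^2F^{out}\|_{H^1}\le C,\qquad\|F\|_1\le C(1+\mu),\qquad \|\langle x\rangle F\|_1\le C(1+\mu)\ \text{ if }N\le4 . \tag{18}$$

### A decay estimate

Let $m(\xi)=1$ if $N\ge5$, and $m(\xi)=|\xi|/\langle\xi\rangle$ if $N\le4$. We claim that, for some $\delta>0$,
$$\big|\langle m(D)^2e^{i\tau\langle D\rangle}F(t'),F(t'')\rangle\big|\le C\langle\tau\rangle^{-2-\delta}(1+\mu(t'))(1+\mu(t'')). \tag{19}$$
Assume $|\tau|\ge1$, and split the multiplier smoothly at $|\xi|\sim\lambda\ge1$. We omit the factors $1+\mu$.

By the standard dispersive estimate, the low-frequency kernel is $O(\lambda^{C_0}|\tau|^{-N/2})$ for some $C_0=C_0(N)$. If $N\le4$, then $m^2=\langle\xi\rangle^{-1}\xi\cdot\nabla\langle\xi\rangle$, and one integration by parts improves the bound to $O(\lambda^{C_0}\langle x\rangle|\tau|^{-1-N/2})$. By (18), the low frequencies contribute $O(\lambda^{C_0}|\tau|^{-5/2})$ in every dimension.

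For the high frequencies, integrate by parts in Fourier space with $\langle\xi\rangle|\xi|^{-2}\xi\cdot\nabla_\xi$. Three integrations bound the pairing of two inner parts by $C|\tau|^{-3}$. By (18), $\|\widehat{F^{out}}\|_{H^2(|\xi|>\lambda)}\le C/\lambda$. So two integrations bound the other pairings by $C\lambda^{-1}|\tau|^{-2}$.

Choosing $\lambda=|\tau|^\delta$ with $\delta=1/(2C_0+2)$ proves (19).

### The free wave

Put $W(t)=e^{it\langle D\rangle}\big(\langle D\rangle(u-Q)+iu_t\big)$. It is bounded in $L^2$, and $W'=ie^{it\langle D\rangle}F$.

For $\hat\phi\in C_c^\infty$ we have $|\langle W'(t),\phi\rangle|\le C_\phi\langle t\rangle^{-N/2}(1+\mu(t))$, which is integrable. So $W(t)$ converges weakly to some $W_+$. Define the real free wave $u_L$ by
$$\langle D\rangle u_L+i\partial_tu_L=e^{-it\langle D\rangle}W_+ .$$
Writing $m=m(D)$, we have $\|m\,\vec e(t)\|_{\mathcal H}=\|m(W(t)-W_+)\|_2$, and
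$$\|m(W(t)-W_+)\|_2^2=\big\langle m^2(W(0)-W_+),\,W(t)-W_+\big\rangle+\lim_{T\to\infty}\big\langle m^2(W(t)-W(0)),\,W(t)-W(T)\big\rangle .$$
The first term tends to zero by weak convergence. The second is at most
$$\int_0^t\!\!\int_t^\infty\big|\langle m^2e^{i(t'-t'')\langle D\rangle}F(t'),F(t'')\rangle\big|\,dt''\,dt' .$$
The integrals of $\mu$ over unit intervals are bounded. So by (19), the region $t''-t'>L$ contributes $O(L^{-\delta})$, uniformly in $t$. The rest is at most $\big(\int_{t-L}^{t+L}\mu\big)^2$, which tends to zero by (17).

Letting $t\to\infty$ and then $L\to\infty$ proves Theorem A. ∎

### Proof of Corollary B

In both examples $yf_0(y)\ge\frac83\int_0^yf_0\ge0$. If $\|f-f_0\|_{C^3}$ is small, then $|f-f_0|\le\epsilon|f_0|$ with $\epsilon$ small. Consequently
$$yf(y)\ge\tfrac52\int_0^yf\ge0,\qquad|f'(y)|\le C\big(1+|y|^{2/(N-2)}\big).$$
Under these two conditions, Cazenave's theorem [4] states that every forward global finite-energy solution is bounded in $\mathcal H$. So case (b) of Theorem A applies. ∎
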